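\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{{\bf 1}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\im}{Im}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{question}{Question}
\newtheorem*{HanYang}{Han--Yang}
\newtheorem*{ZeroFree}{Zero-free half-plane}
\newtheorem*{Incidence}{Fox--Pach--Sheffer--Suk--Zahl}
\theoremstyle{definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title[$\ell^p$-improving in three dimensions]{$\ell^p$-improving for discrete spherical averages in three dimensions}
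\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove $\ell^p$-improving inequalities for averages over lattice spheres in $\Z^3$, where the circle method gives no power saving. Our exponent agrees with the conjectured one to infinite order at $p=2$. It is exactly sharp for $1\le p\le p_0$, where $p_0>8/5$. As an application, Bourgain's conjecture on eigenfunctions of the three-dimensional torus holds up to a loss in the exponent which decays faster than any power of $1/p$. The proof replaces the circle method by an extremal argument for the large spectrum of the sphere, driven by rational rotations. These rotations come from the recently proved zero-free half-plane for Dirichlet $L$-functions.
\end{abstract}

\maketitle

\section{Introduction}

Our starting point is the discrete form of Littman's inequality for spherical averages. For $\lambda\in\N$, put $S_\lambda:=\{x\in\Z^d:|x|^2=\lambda\}$. When this set is not empty, define
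\[
A_\lambda f(x):=|S_\lambda|^{-1}\sum_{y\in S_\lambda}f(x-y).
\]
Hughes \cite{Hughes} and Kesler--Lacey \cite{KL} found the sharp rate of decay of $A_\lambda:\ell^p\to\ell^{p'}$ for $d\ge4$ and $p$ near $2$. The full range was obtained in \cite{HY}.

\begin{HanYang}
Let $d\ge4$, and assume that $4\nmid\lambda$ if $d=4$. If $\frac{d+2}{d}\le p\le2$ and $\epsilon>0$, then
\[
\|A_\lambda f\|_{\ell^{p'}(\Z^d)}\lesssim_{d,p,\epsilon}\lambda^{\epsilon-\frac d2(\frac2p-1)}\|f\|_{\ell^p(\Z^d)}.
\]
\end{HanYang}

All three papers use Magyar's approximation of the multiplier of $A_\lambda$ \cite{Magyar}. Its error term is $O(\lambda^{\epsilon-\frac{d-3}{4}})$, which says nothing when $d=3$. This paper is about that case, and from now on $d=3$.

Call $\lambda$ \emph{admissible} if $\lambda\not\equiv0,4,7\pmod 8$. Every nonempty sphere is a dilate of an admissible one by a power of $2$. For $s\ge1$ put
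\[
\Delta(s):=C_0\exp\big(-c_0(\log s)^2\big),
\]
where $C_0,c_0>0$ are absolute constants fixed in Section~\ref{section:spectrum}. Our main theorem is as follows.

\begin{theorem}\label{theorem:improving}
Let $1\le p<2$ and $t:=\frac2p-1$. For every $\epsilon>0$ and all admissible $\lambda$,
\[
\|A_\lambda f\|_{\ell^{p'}(\Z^3)}\lesssim_{p,\epsilon}\lambda^{\epsilon-\frac{3-\Delta(1/t)}{2}\,t}\,\|f\|_{\ell^p(\Z^3)}.
\]
\end{theorem}

\noindent
The number $3$ cannot be increased, and $\Delta(1/t)$ tends to zero faster than every power of $2-p$. For smaller $p$ we find the exact exponent.

\begin{theorem}\label{theorem:exact}
There is $p_0>\frac85$ such that, for $1\le p\le p_0$, every $\epsilon>0$ and all admissible $\lambda$,
\[
\|A_\lambda f\|_{\ell^{p'}(\Z^3)}\lesssim_{\epsilon}\lambda^{\epsilon-\frac1{2p}}\|f\|_{\ell^p(\Z^3)}.
\]
\end{theorem}

Both results rest on a mean value estimate for exponential sums over the sphere.

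\begin{theorem}\label{theorem:mean}
Let $s\ge1$ and $\epsilon>0$. If $\lambda$ is admissible and $a:S_\lambda\to\C$ satisfies $|a|\le1$, then
\[
\int_{\T^3}\Big|\sum_{x\in S_\lambda}a(x)e^{2\pi ix\cdot\xi}\Big|^s\,d\xi\lesssim_{s,\epsilon}\lambda^{\epsilon+\frac{s-3+\Delta(s)}{2}}.
\]
\end{theorem}

The proof uses the following recent theorem \cite{OpenAI}, known as the quasi-Riemann hypothesis.

\begin{ZeroFree}
No Dirichlet $L$-function vanishes in $\operatorname{Re}s>7/8$.
\end{ZeroFree}

\noindent
It enters only in Lemma~\ref{lemma:primes}, to produce small primes that split in $\mathbb{Q}(\sqrt{-\lambda})$. Any fixed half-plane $\operatorname{Re}s>1-\eta$ would do. Remark~\ref{remark:without} describes what we obtain without it.

\subsection{Motivation}

Let $\eta_p$ be the supremum of those $\eta$ for which $\|A_\lambda\|_{\ell^p\to\ell^{p'}}\lesssim\lambda^{-\eta}$ holds for all admissible $\lambda$. Question~2 of \cite{Hughes}, which grew out of a question of Wright, asks for this exponent. By theorems of Gauss and Siegel, $|S_\lambda|=\lambda^{1/2+o(1)}$ for admissible $\lambda$. The two test functions of \cite{Hughes} therefore give the following upper bounds.

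\begin{example}[a point]
If $f=\one_{\{0\}}$, then $\|A_\lambda f\|_{p'}=|S_\lambda|^{-1/p}$. Hence $\eta_p\le\frac1{2p}$.
\end{example}

\begin{example}[a cube]
If $f$ is the indicator function of a cube of side $10\sqrt\lambda$, then $A_\lambda f=1$ on a positive proportion of that cube. Hence $\eta_p\le\frac32(\frac2p-1)$.
\end{example}

The two bounds cross at $p=5/3$, and the theorem of Han and Yang suggests that there is no other obstruction.

\begin{conjecture}\label{conjecture}
For $1\le p\le2$ we have $\eta_p=\min\{\frac1{2p},\frac32(\frac2p-1)\}$.
\end{conjecture}

Theorem~\ref{theorem:exact} proves this for $p\le p_0$. Theorem~\ref{theorem:improving} shows that
\[
\eta_p=\tfrac32\big(\tfrac2p-1\big)+O_B\big((2-p)^B\big)\qquad\text{for every }B>0.
\]
We do not prove the conjecture for $p_0<p<2$.

The content of Theorem~\ref{theorem:improving} is easiest to see in terms of repeated distances. In a cube with about $\lambda^{3/2}$ lattice points, a typical point has about $\lambda^{1/2}$ neighbours at distance $\sqrt\lambda$. No set of smaller order of magnitude comes close to this.

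\begin{corollary}\label{corollary:distances}
For each $\delta>0$ there is $\delta'>0$ with the following property. If $\lambda$ is admissible and $E\subset\Z^3$ satisfies $|E|\le\lambda^{3/2-\delta}$, then
\[
\#\{(x,y)\in E^2:|x-y|^2=\lambda\}\lesssim_\delta\lambda^{1/2-\delta'}|E|.
\]
\end{corollary}

\noindent
The cube shows that the threshold $3/2$ is optimal.

A second motivation is Bourgain's conjecture on toral eigenfunctions \cite{Bourgain93}. On $\T^3$ it predicts the next inequality with $\Delta$ replaced by $0$.

\begin{corollary}\label{corollary:eigenfunctions}
Let $p\ge6$, $\epsilon>0$ and $\lambda\in\N$. If $F:\T^3\to\C$ has its frequencies in $S_\lambda$, then
\[
\|F\|_{L^p(\T^3)}\lesssim_{p,\epsilon}\lambda^{\epsilon+\frac14-\frac{3-\Delta(p/2)}{2p}}\|F\|_{L^2(\T^3)}.
\]
\end{corollary}

\subsection{Comparison to recent works}

The divisor bound gives Theorem~\ref{theorem:mean} for $s\ge4$ with $1$ in place of $\Delta(s)$. Bourgain and Demeter \cite{BD4} brought incidence geometry into the study of lattice spheres. In three dimensions, Benatar--Maffucci \cite{BM} and Mudgal \cite{Mudgal} used it to bound the even moments in Theorem~\ref{theorem:mean}, with losses that stay above $1/2$.

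To our knowledge, no loss below $1/2$ was known for any $s$. That barrier corresponds to $p=8/5$ in Theorem~\ref{theorem:exact}, and to sets of size $\lambda^{5/4}$ in Corollary~\ref{corollary:distances}. The range $p\le8/5$ of Theorem~\ref{theorem:exact} follows from the incidence theorem of \cite{FPSSZ} alone. To pass it we need Theorem~\ref{theorem:improving}.

For large $p$, Bourgain's conjecture is known when $d\ge4$ \cite{BD13,BDdec}, and without the $\epsilon$-loss when $d\ge5$ \cite{Pezzi}. These proofs use the circle method and do not reach $d=3$.

Several of our tools are borrowed. Moving points of $S_\lambda$ by quaternions of split prime norm is the basis of Linnik's ergodic method; see \cite{ELMV}. The observation that differences of large frequencies are often large goes back to Bourgain \cite{Bourgain89}. The alternative between growth and ring-like structure is modelled on the sum-product theorem \cite{BKT}. Our use of an extremal set is in the spirit of Petridis' proof of Pl\"unnecke's inequality \cite{Petridis}.

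\subsection{Overview of the proofs}

We must show that an exponential sum over $S_\lambda$ is large at only a few frequencies. One case is easy. A plane contains very few points of $S_\lambda$, so by Plancherel's theorem a rational line of small height contains few large frequencies. The whole argument is a reduction to this case.

Let $\Xi$ be a set of large frequencies. Each point of $S_\lambda$ is carried back into $S_\lambda$ by many rational rotations $R$ of small height. One application of the Cauchy--Schwarz inequality replaces $\Xi$ by $(R'-R)\Xi$, which lies in a plane. A second application does not produce a line. That would require two rotations in special position, and a single point of the sphere has too few rotations to guarantee such a pair.

We therefore introduce a second set $W$ of large frequencies, chosen to be extremal. For most rotations $R$, a substantial part of $W+R\,\Xi$ again consists of large frequencies, so extremality forces that part to be small. Now rotations attached to \emph{different} points of the sphere may be compared, and there are enough of them to contain a special pair. This pair places a copy of $\Xi$ on a line inside $W-W$, where we can count it.

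The outcome is a recursion. A loss $\Delta$ at the exponent $s$ yields a loss $6\Delta/s$ at the exponent $10^6s$.

\subsection{Organization of the paper}

Section~\ref{section:notation} fixes notation. Section~\ref{section:rotations} collects facts about lines and rational rotations. Section~\ref{section:spectrum} proves the recursion and Theorem~\ref{theorem:mean}. Section~\ref{section:improving} deduces Theorem~\ref{theorem:improving} and the corollaries, and Section~\ref{section:exact} proves Theorem~\ref{theorem:exact}. Section~\ref{section:questions} lists some questions.

\section{Notation}\label{section:notation}

\begin{itemize}
\item Unless we say otherwise, $\lambda$ is admissible, $N:=\sqrt\lambda$ and $S:=S_\lambda$.
\item $X\lesssim Y$ means $X\le CY$ with $C$ independent of $\lambda$. We write $X\lessapprox Y$ if $X\lesssim_\epsilon N^\epsilon Y$ for every $\epsilon>0$. Thus $N\lessapprox|S|\lessapprox N$.
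\item $\E$ denotes an average over a finite set. For $B\subset S$ we put $\theta(B):=|B|/|S|$.
\item $P$ is the least prime exceeding $2N$, and $e_P(n):=e^{2\pi in/P}$. Reduction modulo $P$ is injective on $S$. For $v\in\Z^3$ we put $v^\perp:=\{\xi\in\F_P^3:v\cdot\xi=0\}$.
\item For $a:S\to\C$, $\xi\in\F_P^3$ and $\tau>0$, define
\[
\widehat a(\xi):=\E_{x\in S}a(x)e_P(x\cdot\xi),\qquad\Spec(a,\tau):=\{\xi\in\F_P^3:|\widehat a(\xi)|\ge\tau\}.
\]
\item We identify $\R^4$ with the quaternions and $\R^3$ with the pure quaternions. We write $\im\alpha$ for the pure part of $\alpha$, and $\langle\alpha,\beta\rangle:=\operatorname{Re}(\bar\alpha\beta)$ for the inner product.
\item For $\alpha\ne0$, the rotation $R_\alpha x:=\alpha x\alpha^{-1}$ of $\R^3$ has transpose $R_{\bar\alpha}$. It is trivial if $\alpha$ is real, and otherwise its axis is $\im\alpha$. If $\alpha\in\Z^4$, then $|\alpha|^2R_\alpha$ is an integer matrix. So $R_\alpha$ acts on $\F_P^3$ whenever $P\nmid|\alpha|^2$.
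\end{itemize}

\section{Lines and rational rotations}\label{section:rotations}

We use the following consequence of the divisor bound; see \cite[Lemma~4]{HZ}. Uniformly over all planes $\Pi\subset\R^3$,
\begin{equation}\label{eq:plane}
|S\cap\Pi|\lessapprox1.
\end{equation}

\begin{lemma}\label{lemma:line}
Let $u\in\Z^3$ with $0<|u|<P$. If $|a|\le1$ and $\tau>0$, then every line $\xi_0+\F_Pu$ contains $\lessapprox|u|\tau^{-2}$ points of $\Spec(a,\tau)$.
\end{lemma}

\begin{proof}
By orthogonality,
\[
\sum_{n\in\F_P}|\widehat a(\xi_0+nu)|^2\le\frac{P}{|S|^2}\,\#\{(x,x')\in S^2:P\mid(x-x')\cdot u\}.
\]
For fixed $x$, the point $x'$ lies on one of $O(|u|)$ planes. By \eqref{eq:plane}, the right side is $\lessapprox|u|$.
\end{proof}

For the rest of this section fix $\epsilon>0$, let $N$ be large in terms of $\epsilon$, and let $N^\epsilon\le M\le N^{1/10}$. Let $\mathcal L$ be the set of primes $\ell\in(M,2M]$ for which $-\lambda$ is a nonzero square modulo $\ell$. Put
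\[
\Gamma:=\{\alpha\in\Z^4:|\alpha|^2\in\mathcal L\},\qquad D:=16|\mathcal L|.
\]

\begin{lemma}\label{lemma:primes}
We have $M/\log M\lesssim D\le M$ and $|\Gamma|\le2MD\le M^2$.
\end{lemma}

\begin{proof}
The character $\chi=\big(\frac{-4\lambda}{\cdot}\big)$ is not principal. The zero-free half-plane and the explicit formula \cite[Chapters~19--20]{Davenport} give
\[
\sum_{\ell\le y}\chi(\ell)\log\ell\lesssim y^{7/8}\log^2(\lambda y),
\]
where the sum runs over primes. Since $M\ge N^\epsilon$, the prime number theorem now gives $|\mathcal L|\sim M/(2\log M)$. By Jacobi's formula there are $8(\ell+1)$ integer quaternions of norm $\ell$. This gives the bound for $|\Gamma|$.
\end{proof}

\begin{remark}\label{remark:without}
Suppose that $\lambda$ stays in a fixed square class, as it does for integer radii. Then Lemma~\ref{lemma:primes} follows from the prime number theorem for progressions, and all our results hold independently of \cite{OpenAI}. More generally, fix $\eta>0$. Classical zero density estimates \cite[Chapter~12]{Montgomery} give the lemma for all large $\lambda\le X$ outside $O_\eta(X^\eta)$ square classes.
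\end{remark}

For $x\in S$, let
\[
\Gamma(x):=\{\alpha\in\Gamma:R_{\bar\alpha}x\in\Z^3\}.
\]
If $\alpha\in\Gamma(x)$, then $R_{\bar\alpha}x\in S$ and $e_P(R_{\bar\alpha}x\cdot\xi)=e_P(x\cdot R_\alpha\xi)$ for all $\xi\in\F_P^3$. The next lemma is classical.

\begin{lemma}\label{lemma:Linnik}
The sets $\Gamma(x)$ have the following properties.
\begin{enumerate}
\item[(i)] $|\Gamma(x)|=D$ for every $x\in S$.
\item[(ii)] $\E_{x\in S}\E_{\alpha\in\Gamma(x)}F(R_{\bar\alpha}x)=\E_{x\in S}F(x)$ for every $F:S\to\C$.
\item[(iii)] $|\Gamma(x)\cap\Gamma(x')|\lesssim\log N$ whenever $x'\ne\pm x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\ell\in\mathcal L$. The integer quaternions modulo $\ell$ form a ring isomorphic to $M_2(\F_\ell)$, in which the norm is the determinant and conjugation is the adjugate. A quaternion $\alpha$ of norm $\ell$ becomes a matrix of rank one. Its image is a line $L_\alpha\subset\F_\ell^2$, which is also the kernel of $\bar\alpha$.

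We have $L_\alpha=L_\beta$ if and only if $\ell\mid\bar\alpha\beta$. This happens exactly when $\beta$ is $\alpha$ times one of the eight units. There are $8(\ell+1)$ quaternions of norm $\ell$, so each of the $\ell+1$ lines arises exactly eight times.

Now $\alpha\in\Gamma(x)$ if and only if $\ell\mid\bar\alpha x\alpha$, that is, if and only if $x$ preserves $L_\alpha$. The characteristic polynomial of $x$ is $T^2+\lambda$, which has two distinct roots in $\F_\ell$. So $x$ preserves exactly two lines, and (i) follows.

The map $(x,\alpha)\mapsto(R_{\bar\alpha}x,\bar\alpha)$ is an involution of the set of pairs with $\alpha\in\Gamma(x)$. Together with (i), this gives (ii).

Suppose that $x$ and $x'$ preserve a common line modulo $\ell$. Then their commutator $2\,x\times x'$ is nilpotent modulo $\ell$, so $\ell$ divides $|x\times x'|^2$. If $x'\ne\pm x$, this is a nonzero integer of size at most $\lambda^2$. Only $O(\log N)$ primes divide it, which proves (iii).
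\end{proof}

We next describe the difference of two rotations.

\begin{lemma}\label{lemma:difference}
Let $\alpha,\beta\in\Gamma$ with $\beta\ne\pm\alpha$. Put $u:=\im(\bar\alpha\beta)$ and $v':=\im(\beta\bar\alpha)$.
\begin{enumerate}
\item[(i)] We have $0<|u|,|v'|\le2M$. On $\F_P^3$, the map $R_\beta-R_\alpha$ has kernel $\F_Pu$, and its image lies in $(v')^\perp$.
\item[(ii)] Let $v\in\Z^3$ satisfy $0<|v|\le M$ and $u\cdot v=0$. Then $R_\beta-R_\alpha$ maps $v^\perp$ into a line $\F_Pu'$, where $u'\in\Z^3$ and $0<|u'|\lesssim M^4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The norms of $\alpha$ and $\beta$ are prime and $\beta\neq\pm\alpha$, so $\beta$ is not a real multiple of $\alpha$. Hence $u$ and $v'$ are nonzero. We have
\[
R_\beta-R_\alpha=R_\alpha(R_{\bar\alpha\beta}-1)=(R_{\beta\bar\alpha}-1)R_\alpha.
\]
Over $\R$, this map therefore has kernel $\R u$, and its image is the plane orthogonal to $v'$. The integer matrix $Q:=|\alpha|^2|\beta|^2(R_\beta-R_\alpha)$ has entries $O(M^2)$. Its nonzero minors of order two are smaller than $P$, so it still has rank two modulo $P$. This proves (i).

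For (ii), note that $u$ and $u\times v$ are orthogonal to $v$. Their cross product is nonzero and of length less than $P$, so they span $v^\perp$ over $\F_P$. We may take $u':=Q(u\times v)$.
\end{proof}

Call $(\alpha,\beta)\in\Gamma^2$ a \emph{special pair for $v$} if $\beta\ne\pm\alpha$ and $\im(\bar\alpha\beta)\cdot v=0$. The set $\Gamma$ has nearly $M^2$ elements. The last lemma of this section finds special pairs in every subset which is not too sparse.

\begin{lemma}\label{lemma:special}
Let $v\in\Z^3$ with $0<|v|\le M^{1/2}$. There is an absolute constant $C$ such that every subset of $\Gamma$ with more than $CM^{11/6}|v|^{5/3}$ elements contains a special pair for $v$.
\end{lemma}

\begin{proof}
Consider the bilinear form
\[
\omega(\alpha,\beta):=\langle\alpha v,\beta\rangle=\im(\bar\alpha\beta)\cdot v
\]
on $\R^4$. It is alternating and nondegenerate. Put $U:=\sqrt{2M}$, so that $|\alpha|\le U$ on $\Gamma$.

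For $\alpha\in\Gamma$, the linear form $\omega(\alpha,\cdot)$ has integer coefficients of size at most $U|v|$. By the pigeonhole principle there is a nonzero $\gamma\in\Z^4$ with $\omega(\alpha,\gamma)=0$ and $|\gamma|\le G$, where $G$ is a constant multiple of $(U|v|)^{1/3}$. Note that $G\le U$. Choose one such $\gamma$ for each $\alpha$, and give $\alpha$ the label $(\gamma,\alpha+\Z\gamma)$.

We count the labels. There are $O(G^4)$ choices of $\gamma$. The hyperplane $\omega(\cdot,\gamma)=0$ contains $O(U^3)$ integer points of length at most $2U$. Each coset $\alpha+\Z\gamma$ that occurs lies in this hyperplane and contains at least $U/G$ of those points. So the number of labels is
\[
O(G^5U^2)=O(M^{11/6}|v|^{5/3}).
\]
If $C$ is large, then three elements of our subset share a label. Two of them satisfy $\beta\ne\pm\alpha$. Since $\beta\in\alpha+\Z\gamma$, we have $\omega(\alpha,\beta)=0$.
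\end{proof}

\section{The large spectrum of the sphere}\label{section:spectrum}

Let $s\ge1$ and $\Delta\ge0$. We say that $H(s,\Delta)$ holds if
\[
|\Spec(a,1/K)|\lessapprox N^\Delta K^s
\]
uniformly for admissible $\lambda$, all $K\ge1$, and all $a:S\to\C$ with $|a|\le1$. This property persists when $s$ or $\Delta$ is increased. Clearly $H(1,3)$ holds. Plancherel's theorem gives $\sum_\xi|\widehat a(\xi)|^2\le P^3/|S|$, so $H(2,2)$ holds as well.

\begin{proposition}\label{proposition:recursion}
Let $s\ge4$ and $0\le\Delta\le2$. Then $H(s,\Delta)$ implies $H(10^6s,6\Delta/s)$.
\end{proposition}

The proposition is the combination of two lemmas. In both, $\epsilon>0$ is fixed and $N$ is large in terms of $\epsilon$, $s$ and $\Delta$. Any factor which is $\lessapprox1$ can then be absorbed into a small power of $K$ or $J$, and we shall do so freely. The first lemma moves the spectrum into a plane.

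\begin{lemma}\label{lemma:flatten}
Let $N^\epsilon\le K\le N^{1/30}$ and $J:=K^{18}$, and let $|a|\le1$. Then there are a function $a':S\to\C$ with $|a'|\le1$, and a vector $v\in\Z^3$ with $0<|v|\le J$, such that
\[
|\Spec(a,1/K)|\le J\,|\Spec(a',1/J)\cap v^\perp|.
\]
\end{lemma}

The second lemma bounds the spectrum in a plane.

\begin{lemma}\label{lemma:planar}
Assume $H(s,\Delta)$, where $s\ge4$ and $0\le\Delta\le2$. Let $N^\epsilon\le J\le N^{1/2000}$. If $|a|\le1$ and $v\in\Z^3$ satisfies $0<|v|\le J$, then
\[
|\Spec(a,1/J)\cap v^\perp|\le J^{20200s}N^{6\Delta/s}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{proposition:recursion}]
For $N^\epsilon\le K\le N^{1/36000}$ the two lemmas give
\[
|\Spec(a,1/K)|\le K^{10^6s}N^{6\Delta/s}.
\]
For larger $K$ the trivial bound $P^3\lesssim K^{108000}$ suffices. For smaller $K$ we replace $K$ by $N^\epsilon$. This costs a factor $N^{10^6s\epsilon}$, which is acceptable because $\epsilon$ is arbitrary.
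\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:mean}]
Put $s_j:=10^{6(j+1)}$, $\Delta_0:=2$ and $\Delta_{j+1}:=6\Delta_j/s_j$. By induction, $H(s_j,\Delta_j)$ holds and $\Delta_j\le2\cdot10^{-3j(j-1)}$. We can therefore fix $C_0$ and $c_0$ so that $H(s,\Delta(s))$ holds for every $s\ge1$.

Sum this estimate over dyadic $K\le N^3$, and treat the smaller values of $|\widehat a|$ trivially. We obtain
\[
\sum_{\xi\in\F_P^3}|\widehat a(\xi)|^s\lessapprox N^{\Delta(s)}.
\]
Apply this to the function $a(x)e^{2\pi ix\cdot\zeta}$ and integrate over $\zeta\in\T^3$. The integral in the theorem is then seen to be $\lessapprox|S|^sP^{-3}N^{\Delta(s)}$, as required.
\end{proof}

\subsection{Proof of Lemma~\ref{lemma:flatten}}

Use the notation of Section~\ref{section:rotations} with $M:=K^3$, so that $D\ge4K^2$. By Lemma~\ref{lemma:Linnik}(ii),
\[
\widehat a(\xi)=\E_{x\in S}\E_{\alpha\in\Gamma(x)}a(R_{\bar\alpha}x)\,e_P(x\cdot R_\alpha\xi).
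\]
For $\alpha,\beta\in\Gamma$, put $a_{\alpha,\beta}(x):=a(R_{\bar\beta}x)\overline{a(R_{\bar\alpha}x)}$ if $\alpha,\beta\in\Gamma(x)$, and $a_{\alpha,\beta}(x):=0$ otherwise. The Cauchy--Schwarz inequality in $x$ gives
\[
|\widehat a(\xi)|^2\le\frac2D+\frac1{D^2}\sum_{\substack{\alpha,\beta\in\Gamma\\ \beta\ne\pm\alpha}}\big|\widehat{a_{\alpha,\beta}}\big((R_\beta-R_\alpha)\xi\big)\big|.
\]
Recall that $|\Gamma|\le2MD$. So for each $\xi\in\Spec(a,1/K)$, one term of this sum is at least $(8K^2M^2)^{-1}$, which exceeds $1/J$.

There are at most $M^4$ pairs $(\alpha,\beta)$. One pair therefore works for at least a proportion $M^{-4}$ of the points of $\Spec(a,1/K)$. Fix it, and put $a':=a_{\alpha,\beta}$ and $v:=\im(\beta\bar\alpha)$.

By Lemma~\ref{lemma:difference}(i), the map $R_\beta-R_\alpha$ sends these points into $\Spec(a',1/J)\cap v^\perp$. Its fibres are lines whose direction has length at most $2M$. By Lemma~\ref{lemma:line}, each fibre contains $\lessapprox MK^2$ points of $\Spec(a,1/K)$. Since $M^4\cdot MK^2=K^{17}$, the lemma follows.\qed

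\subsection{Proof of Lemma~\ref{lemma:planar}}

Let $\Xi:=\Spec(a,1/J)\cap v^\perp$, which we may assume is not empty. Use the notation of Section~\ref{section:rotations} with $M:=J^{200}$, and put $r:=48s$.

\medskip\noindent\emph{Step 1: the points that see $\Xi$.}
Choose unimodular numbers $c_\xi$ with $c_\xi\widehat a(\xi)=|\widehat a(\xi)|$, and set
\[
h(x):=\E_{\xi\in\Xi}c_\xi\, e_P(x\cdot\xi).
\]
Then $|h|\le1$ and $\E_{x\in S}a(x)h(x)\ge1/J$. So $|h|\ge\frac1{2J}$ on a subset of $S$ of density at least $\frac1{2J}$.

Say that $\alpha$ \emph{serves} $x$ if $\alpha\in\Gamma(x)$ and $|h(R_{\bar\alpha}x)|\ge\frac1{2J}$. By Lemma~\ref{lemma:Linnik}, a point of $S$ is served by at most $D$ quaternions, and on average by at least $\frac D{2J}$. Let $S^*$ be the set of points served by at least $\frac D{4J}$ quaternions. Then $\theta(S^*)\ge\frac1{4J}$.

\medskip\noindent\emph{Step 2: an extremal spectrum.}
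Consider all nonempty sets $B\subset S^*$ and $W\subset\F_P^3$, and all functions $b$ on $S$ with $|b|\le\one_B$. By compactness we may choose them so as to maximize
\[
\tau\,|W|^{1/r}\,\theta(B)^{-23/24},\qquad\text{where }\tau:=\min_{w\in W}|\widehat b(w)|.
\]
Fix this choice. For all $B'\subset S^*$, all $|b'|\le\one_{B'}$ and all $\tau'>0$, maximality gives
\begin{equation}\label{eq:extremal}
|\Spec(b',\tau')|\le|W|\left(\frac{\tau}{\tau'}\Big(\frac{\theta(B')}{\theta(B)}\Big)^{23/24}\right)^{r}.
\end{equation}

We need a lower bound for $\tau$. The competitor given by $S^*$, $\{0\}$ and $\one_{S^*}$ shows that the maximum is at least $(4J)^{-1/24}$. On the other hand $\tau\le\theta(B)$, and $H(s,\Delta)$ gives $|W|\le JN^\Delta\tau^{-s}$. Hence
\[
(4J)^{-1/24}\le\tau^{1/24}|W|^{1/r}\le\tau^{1/48}(JN^\Delta)^{1/(48s)},
\]
and so
\begin{equation}\label{eq:tau}
\tau\ge J^{-3}N^{-\Delta/s}.
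\end{equation}
This is the only use of $H(s,\Delta)$. Since $\Delta/s\le1/2$, it implies in particular that $\tau|S|\ge D$.

\medskip\noindent\emph{Step 3: many quaternions are useful.}
Choose unimodular numbers $d_w$ with $d_w\widehat b(w)=|\widehat b(w)|$. Define
\[
g(x):=\E_{w\in W}d_w\,e_P(x\cdot w),\qquad m(X):=\E_{x\in S}\one_X(x)|g(x)|.
\]
Then $m(B)\ge\tau$, and each point has $m$-measure at most $1/|S|$. Let $B_\alpha$ be the set of points of $B$ served by $\alpha$. Since $B\subset S^*$,
\[
\sum_{\alpha\in\Gamma}m(B_\alpha)\ge\frac D{4J}\,m(B).
\]
Lemma~\ref{lemma:Linnik}(iii) and the inequality $m(B)|S|\ge D$ give
\[
\sum_{\alpha\in\Gamma}m(B_\alpha)^2\lesssim m(B)^2\log N+\frac{D\,m(B)}{|S|}\lesssim m(B)^2\log N.
\]
Because $|\Gamma|\le2MD$, those $\alpha$ with $m(B_\alpha)<m(B)/(16JM)$ contribute at most half of our lower bound for the first sum. By the Cauchy--Schwarz inequality, the number of remaining $\alpha$ is $\gtrsim D^2/(J^2\log N)$. This is at least $2M^2/J^3$.

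We also have $\sum_\alpha\theta(B_\alpha)\le D\,\theta(B)\le M\theta(B)$. So at most $M^2/J^3$ quaternions satisfy $\theta(B_\alpha)>J^3\theta(B)/M$. We are left with a set $\Gamma'\subset\Gamma$ of size at least $M^2/J^3$ on which
\begin{equation}\label{eq:useful}
m(B_\alpha)\ge\frac{\tau}{16JM}\qquad\text{and}\qquad\theta(B_\alpha)\le\frac{J^3}{M}\,\theta(B).
\end{equation}

\medskip\noindent\emph{Step 4: much of $W+R_\alpha\Xi$ lies in a small set.}
Fix $\alpha\in\Gamma'$, and put
\[
\tau_0:=\tau J^3M^{-23/24},\qquad\tau_1:=\frac{\tau}{64J^2M}.
\]
Choose $|b_\alpha|\le\one_{B_\alpha}$ so that $b_\alpha(x)g(x)h(R_{\bar\alpha}x)=|g(x)h(R_{\bar\alpha}x)|$ on $B_\alpha$. Regard
\[
Z:=|\widehat{b_\alpha}(w+R_\alpha\xi)|
\]
as a random variable, with $(w,\xi)$ uniformly distributed in $W\times\Xi$. Expanding $g$ and $h$, and using \eqref{eq:useful}, we find
\[
\E Z\ge\frac1{|S|}\sum_{x\in B_\alpha}|g(x)h(R_{\bar\alpha}x)|\ge\frac{m(B_\alpha)}{2J}\ge2\tau_1.
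\]
By \eqref{eq:extremal} and \eqref{eq:useful},
\begin{equation}\label{eq:tail}
|\Spec(b_\alpha,\tau')|\le|W|\,(\tau_0/\tau')^r\qquad\text{for all }\tau'>0.
\end{equation}
For fixed $\xi$ the map $w\mapsto w+R_\alpha\xi$ is injective. So \eqref{eq:tail} gives $\mathbb P(Z\ge\tau')\le(\tau_0/\tau')^r$, and hence $\E Z^2\le2\tau_0^2$. By the Cauchy--Schwarz inequality,
\[
\mathbb P(Z\ge\tau_1)\ge\frac{\tau_1^2}{2\tau_0^2}\ge J^{-11}M^{-1/12}.
\]
Put $W_\alpha:=\Spec(b_\alpha,\tau_1)$. Using \eqref{eq:tail} once more, we have shown that for each $\alpha\in\Gamma'$,
\begin{equation}\label{eq:absorb}
\mathbb P(w+R_\alpha\xi\in W_\alpha)\ge J^{-11}M^{-1/12}\qquad\text{and}\qquad|W_\alpha|\le M^r|W|.
\end{equation}

\medskip\noindent\emph{Step 5: a special pair.}
Let $n(w,\xi)$ be the number of $\alpha\in\Gamma'$ with $w+R_\alpha\xi\in W_\alpha$. It never exceeds $M^2$. By \eqref{eq:absorb}, its mean is at least $M^{23/12}J^{-14}$. So with probability at least $1/M$ we have
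\[
n(w,\xi)\ge\tfrac12M^{23/12}J^{-14}=\tfrac12M^{11/6}J^{8/3}.
\]
Since $|v|\le J$, Lemma~\ref{lemma:special} shows that the quaternions counted by $n(w,\xi)$ then include a special pair for $v$.

There are at most $M^4$ pairs. Hence there is one special pair $(\alpha,\beta)\in(\Gamma')^2$ for which the set
\[
\Omega:=\{(w,\xi)\in W\times\Xi:\ w+R_\alpha\xi\in W_\alpha,\ w+R_\beta\xi\in W_\beta\}
\]
satisfies $|\Omega|\ge M^{-5}|W||\Xi|$.

\medskip\noindent\emph{Step 6: counting on lines.}
Let $\Sigma:=\Spec(\one_S,\tau^2/2)$. Let $T$ be the number of triples $(w,w',\xi)$ with $(w,\xi)\in\Omega$, $(w',\xi)\in\Omega$ and $w-w'\in\Sigma$. We estimate $T$ from both sides.

For any $W'\subset W$, the Cauchy--Schwarz inequality gives
\[
\tau^2|W'|^2\le\Big|\E_{x\in S}b(x)\sum_{w\in W'}d_w\,e_P(x\cdot w)\Big|^2\le\sum_{w,w'\in W'}|\widehat{\one_S}(w-w')|.
\]
So at least $\frac12\tau^2|W'|^2$ pairs of points of $W'$ have their difference in $\Sigma$. Apply this to the fibre of $\Omega$ over each $\xi$, and sum over $\xi$. We get
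\begin{equation}\label{eq:lower}
T\ge\frac{\tau^2|\Omega|^2}{2|\Xi|}\ge\tfrac12\tau^2M^{-10}|W|^2|\Xi|.
\end{equation}

For the upper bound, attach to a triple the two points
\[
y:=w+R_\alpha\xi\in W_\alpha,\qquad y':=w'+R_\beta\xi\in W_\beta.
\]
By \eqref{eq:absorb} there are at most $M^{2r}|W|^2$ choices for $(y,y')$. Fix one. Then
\[
w-w'=y-y'+(R_\beta-R_\alpha)\xi.
\]
Recall that $\xi\in v^\perp$ and that $(\alpha,\beta)$ is special for $v$. By Lemma~\ref{lemma:difference}(ii), $w-w'$ lies on a fixed line whose direction has length $O(M^4)$. It also lies in $\Sigma$. By Lemma~\ref{lemma:line}, it takes $\lessapprox M^4\tau^{-4}$ values.

Fix $w-w'$ as well. This determines $(R_\beta-R_\alpha)\xi$. By Lemma~\ref{lemma:difference}(i), $\xi$ now lies on a fixed line whose direction has length at most $2M$. Since $\xi\in\Spec(a,1/J)$, Lemma~\ref{lemma:line} leaves $\lessapprox MJ^2$ values of $\xi$. Finally, $y$, $y'$ and $\xi$ determine $w$ and $w'$. Thus
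\begin{equation}\label{eq:upper}
T\lessapprox M^{2r+5}J^2\tau^{-4}|W|^2.
\end{equation}

Comparing \eqref{eq:lower} with \eqref{eq:upper}, and then using \eqref{eq:tau}, we conclude that
\[
|\Xi|\le M^{2r+16}\tau^{-6}\le M^{2r+17}N^{6\Delta/s}.
\]
Since $2r+17\le101s$ and $M=J^{200}$, this proves the lemma.\qed

\section{Improving inequalities and eigenfunctions}\label{section:improving}

Write $\Phi(\xi):=\sum_{x\in S}e^{2\pi ix\cdot\xi}$. Theorem~\ref{theorem:mean} gives
\begin{equation}\label{eq:Phi}
\|\Phi\|_{L^s(\T^3)}\lessapprox N^{1-\frac{3-\Delta(s)}{s}}\qquad\text{for each }s\ge1.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{theorem:improving}]
The multiplier of $A_\lambda$ is $\Phi/|S|$. Take $s=1/t$, so that $\frac1p=\frac1s+\frac1{p'}$. H\"older's inequality and two applications of the Hausdorff--Young inequality give
\[
\|A_\lambda f\|_{p'}\le|S|^{-1}\|\Phi\|_{s}\|f\|_p.
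\]
Now apply \eqref{eq:Phi}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:distances}]
Choose $t\in(0,1)$ so small that $\Delta(1/t)\le\delta$. By Theorem~\ref{theorem:improving}, the number of pairs is
\[
|S|\,\langle A_\lambda\one_E,\one_E\rangle\lessapprox\lambda^{\frac12-\frac{3-\delta}{2}t}|E|^{1+t}\le\lambda^{\frac12-\frac{\delta t}{2}}|E|.
\]
We may take $\delta'=\delta t/3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:eigenfunctions}]
We have $S_{4\lambda}=2S_\lambda$, and the claimed exponent is positive. So we may assume that $\lambda$ is admissible. The orthogonal projection of $L^2(\T^3)$ onto the frequencies in $S$ is convolution with $\Phi$. By Young's inequality, its norm from $L^{p'}$ to $L^p$ is at most $\|\Phi\|_{p/2}$. The $TT^*$ identity then gives
\[
\|F\|_p\le\|\Phi\|_{p/2}^{1/2}\|F\|_2,
\]
and \eqref{eq:Phi} completes the proof.
\end{proof}

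\section{The exact exponent for small $p$}\label{section:exact}

For finite sets $E,F\subset\Z^3$, let $I(E,F)$ be the number of pairs $(x,y)\in E\times F$ with $x-y\in S$. We combine Theorem~\ref{theorem:improving} with the following case of \cite[Theorem~1.5]{FPSSZ}.

\begin{Incidence}
Suppose that $m$ points and $n$ spheres are given in $\R^3$, and that no two of the points both lie on $k$ of the spheres. Then, for every $\epsilon>0$, the number of incidences is $O_{k,\epsilon}(m^{4/5+\epsilon}n^{3/5}+m+n)$.
\end{Incidence}

\begin{lemma}\label{lemma:incidence}
If $E$ and $F$ lie in a cube of side $10N$, then
\[
I(E,F)\lessapprox(|E||F|)^{7/10}+|E|+|F|.
\]
\end{lemma}

\begin{proof}
By symmetry we may assume that $|E|\le|F|$. Fix $0<\epsilon<1$. By \eqref{eq:plane}, two distinct points both lie on $O_\epsilon(N^\epsilon)$ of the spheres $y+S$ with $y\in F$.

Keep each $y\in F$ independently with probability $N^{-2\epsilon}$, and let $k:=\lceil10/\epsilon\rceil$. The probability that some two points of $E$ both lie on $k$ of the retained spheres is $O_\epsilon(N^{6-\epsilon k})=O_\epsilon(N^{-4})$. Outside this event the incidence theorem applies. Taking expectations, we obtain
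\[
N^{-2\epsilon}I(E,F)\lesssim_\epsilon|E|^{4/5+\epsilon}|F|^{3/5}+|E|+|F|+N^{-4}I(E,F).
\]
For large $N$ the last term can be absorbed into the left side. The lemma follows because $|E|\le|F|\lesssim N^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:exact}]
Let $E$ and $F$ lie in a cube of side $10N$. Put $I:=I(E,F)$ and $G:=(|E||F|)^{1/2}$. We claim that there is an absolute constant $t_0\in(0,\frac14)$ such that
\begin{equation}\label{eq:restricted}
I\lessapprox N^{(1-t_0)/2}G^{1+t_0}.
\end{equation}

Suppose first that $G^{7/5}\le\max\{|E|,|F|\}$. Lemma~\ref{lemma:incidence} then gives $I\lessapprox\max\{|E|,|F|\}$, and trivially $I\lessapprox N\min\{|E|,|F|\}$. A weighted geometric mean of these two bounds gives \eqref{eq:restricted} for every $t_0\in(0,1)$.

In the opposite case, Lemma~\ref{lemma:incidence} gives $I\lessapprox G^{7/5}$. Fix $t_1\in(0,\frac14)$ with $\Delta(1/t_1)\le\frac14$. Theorem~\ref{theorem:improving} gives
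\[
I\lessapprox N^{1-\frac{11}{4}t_1}G^{1+t_1}.
\]
Taking geometric means, we get $I\lessapprox N^{\varphi(t)}G^{1+t}$ for $t_1\le t\le\frac25$. Here $\varphi$ is the affine function with $\varphi(t_1)=1-\frac{11}4t_1$ and $\varphi(\frac25)=0$. For $t<\frac25$ we have $\varphi(t)<1-\frac52t$, so $\varphi(\frac14)<\frac38$. By continuity, $\varphi(t_0)\le\frac{1-t_0}2$ for some $t_0\in(t_1,\frac14)$. This proves \eqref{eq:restricted}.

Put $p_0:=2/(1+t_0)$, which exceeds $8/5$. Then \eqref{eq:restricted} says that
\[
\langle A_\lambda\one_E,\one_F\rangle\lessapprox N^{-1/p_0}(|E||F|)^{1/p_0}.
\]
A function supported in our cube splits into $O(\log N)$ dyadic level sets and a negligible remainder. Hence
\[
\|A_\lambda f\|_{p_0'}\lessapprox N^{-1/p_0}\|f\|_{p_0}
\]
whenever $f$ is supported in a cube of side $N$.

For general $f$, tile $\R^3$ by such cubes and split $f$ accordingly. The images of the pieces under $A_\lambda$ have boundedly overlapping supports, and $p_0'\ge p_0$. So the same estimate holds for $f$. Interpolation with $\|A_\lambda\|_{\ell^1\to\ell^\infty}=|S|^{-1}$ gives the range $1\le p\le p_0$.
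\end{proof}

\section{Further questions}\label{section:questions}

Proposition~\ref{proposition:recursion} makes the loss tend to zero quickly, but never makes it vanish.

\begin{question}
Does $H(s,0)$ hold for some finite $s$?
\end{question}

\noindent
A positive answer would give Conjecture~\ref{conjecture} on an interval ending at $p=2$, and Bourgain's conjecture on $\T^3$ for large $p$. If $H(5,0)$ holds, then so does all of Conjecture~\ref{conjecture}.

\begin{question}
Can Corollary~\ref{corollary:distances} be proved for every admissible $\lambda$ without small split primes?
\end{question}

\begin{question}
Do our theorems hold for every positive definite ternary form? When the class number exceeds one, the rotations of Lemma~\ref{lemma:Linnik} move between different lattices in the genus.
\end{question}

\end{document}
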